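\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[parfill]{parskip}
\setlist{nosep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\coker}{coker}
\newcommand{\at}{\mathrm{at}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mT}{\mathbb{T}}
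\newcommand{\mE}{\mathbb{E}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fP}{\mathfrak{P}}

\begin{document}

\title[Nakai's conjecture for complete intersections]{Bessel symbols and Nakai's conjecture for complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nakai's conjecture for local complete intersections in characteristic zero: if the ring of differential operators is generated by functions and derivations, then the variety is smooth. There is no restriction on the dimension, the codimension or the singular locus, and no grading is assumed. More strongly, on a singular reduced local complete intersection the differential operators are not even a finitely generated module over the subring generated by functions and derivations. The main step is to show that the symbols of the Bessel operators on a quadratic cone have analogues on every normal complete intersection singularity. For this we combine the symplectic structure of the cotangent bundle with a computation of supertraces.
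\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Nakai's conjecture}

Let $A$ be a finitely generated algebra over a field $k$ of characteristic zero. Its ring $\cD(A)$ of $k$-linear differential operators contains the subring $\Delta(A)$ generated by $A$ and $\Der_k(A)$. By a theorem of Grothendieck the two rings agree if $A$ is regular. Nakai's conjecture, first recorded by Mount and Villamayor~\cite{MV}, is the converse:
\[
\cD(A)=\Delta(A)\quad\Longrightarrow\quad A\text{ is regular}.
\]
Many authors work with a weaker form, in which each operator of order $q$ is assumed to be a combination of products of at most $q$ derivations (see \cite{Si,LXZ}). We use the form displayed above. Becker~\cite{Be} and Rego~\cite{Re} showed that Nakai's conjecture implies the Zariski--Lipman conjecture, which asserts that $A$ is regular if $\Der_k(A)$ is projective.

\subsection*{Bessel operators}

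Representation theory supplies a model for the operators one has to find. In their construction of a minimal representation of $OSp(p,q|2n)$, Barbier and Frahm~\cite{BF} let the Lie superalgebra act on a quadratic cone. One part of it acts by functions and vector fields. The remaining part acts by Bessel operators, which are tangential to the cone for a single value of a parameter, determined by the superdimension. On the ordinary cone $x_1^2+\dots+x_m^2=0$, $m\geq3$, where they have a longer history (see \cite{LSS,KM}), these operators are
\[
(2\mE+m-2)\partial_j-x_j(\partial_1^2+\dots+\partial_m^2),
\]
with $\mE$ the Euler operator. They lower degrees and the tangential vector fields do not, so they lie outside $\Delta(A)$. Their symbols $b_j$ satisfy
\begin{equation}\label{eq:bessel}
x_ib_j-x_jb_i=2\,\mE\cdot L_{ij},
\end{equation}
where $L_{ij}$ is the symbol of $x_i\partial_j-x_j\partial_i$. They are functions on the cotangent bundle of the punctured cone. On the spectrum of the algebra generated by the vector fields they have a pole along a divisor lying over the vertex.

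\subsection*{Bessel symbols on complete intersections}

The goal of this paper is to show that similar poles occur on singular normal complete intersections. We call a tangential symbol a \emph{Bessel symbol} if it is not integral over the algebra generated by the vector fields. The approach consists of the following steps:
\begin{itemize}
\item Localise at a generic point of the singular locus.
\item Show that, if there is no Bessel symbol, a small number $N$ of vector fields generate the tangent bundle of the punctured spectrum.
\item Show that a partial Euler characteristic $h(q)$ of the $q$-th symmetric power of the tangent complex grows at least like $q^{N+1}$.
\item Show that, if there is no Bessel symbol, $h(q)$ grows at most like $q^{N-1}$.
\item Pass from symbols to operators.
\end{itemize}

The fourth step is the heart of the paper. The $N$ vector fields and the Jacobian matrix form a complex with three terms, and we compute the Euler characteristics of its symmetric powers as supertraces. A recursion governed by the superdimension reduces the leading terms to a single supertrace. The Liouville form shows that this one contains a Pfaffian of Poisson brackets as a factor. The Pfaffian lies in the Jacobian ideal, which annihilates another factor.

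The outcome is that \emph{Nakai's conjecture holds for every local complete intersection} (Corollary~\ref{cor:nakai}). In fact, if such a ring $A$ is reduced and singular, then $\cD(A)$ is not finitely generated as a left or right $\Delta(A)$-module (Theorem~\ref{thm:main}).

\subsection*{Relation to other work}

The conjecture is known for irreducible curves~\cite{MV}, plane curves~\cite{Si}, invariants of finite groups~\cite{Is}, monomial rings~\cite{Sc} and varieties with smooth normalisation~\cite{Tr}. For hypersurfaces, the weaker form was proved for isolated singularities of modality at most two by Li, Xiao and Zuo~\cite{LXZ}, and for isolated weighted homogeneous singularities by Yau, Zhu and Zuo~\cite{YZZ}. These two papers are the closest to ours. They exhibit an operator of order two. Our method gives no bound on the order, but it applies to any number of equations and to arbitrary singularities.

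The Zariski--Lipman conjecture for local complete intersections is due to K\"allstr\"om~\cite{Ka}. We do not use it, and it follows again from our theorem and \cite{Be,Re}. A counterexample to the general Zariski--Lipman conjecture has been announced in \cite{OA}. If it is correct, then Nakai's conjecture also fails without a hypothesis on the singularities.

Several of our tools are borrowed. The role of codimension two in deciding whether a ring of operators is all of $\cD(A)$ is familiar from \cite{LSS}. The treatment of partial Euler characteristics goes back to Serre and Lichtenbaum~\cite{Li}, and the formalism of Atiyah classes and traces is that of \cite{Il,BuF}. In dimension one we adapt the argument of Traves~\cite{Tr}.

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} fixes the local setting and introduces traces with support. In Section~\ref{sec:bessel} we define Bessel symbols and state the existence theorem (Theorem~\ref{thm:bessel}). The lower bound for $h(q)$ is obtained in Section~\ref{sec:lower} and the upper bound in Section~\ref{sec:upper}. Section~\ref{sec:operators} contains the main theorem, and Section~\ref{sec:open} lists some questions. The Appendix collects the standard facts we need on the Riemann--Roch theorem and on filtered modules.

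\section{Preliminaries and notations}\label{sec:prelim}

Throughout, $k$ is a field of characteristic zero. A finitely generated $k$-algebra is a local complete intersection if each of its local rings is the quotient of a regular local ring by a regular sequence. Derivations and differential operators are $k$-linear, and their formation commutes with localisation. We write $\ell$ for length.

\subsection{The local setting}\label{sec:setting}

In Sections~\ref{sec:prelim}--\ref{sec:upper} we fix
\[
R=P/(f_1,\dots,f_c),\qquad c\geq1,
\]
where $(P,\fm_P)$ is a regular local ring essentially of finite type over $k$ and $f_1,\dots,f_c\in\fm_P^2$ is a regular sequence. Let $\fm$ be the maximal ideal of $R$. We assume that $d:=\dim R\geq2$ and that $U:=\Spec R\setminus\{\fm\}$ is regular. So $R$ is a normal Cohen--Macaulay domain.

The residue field need not be algebraic over $k$. Choose $t_1,\dots,t_r\in R$ lifting a transcendence basis of it and set $K=k(t_1,\dots,t_r)\subset R$. Then $R$ is the local ring of a closed point on a $K$-variety of dimension $d$. We put
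\[
\rho:=d+r,\qquad n:=\rho+c,\qquad N:=\rho+d-2 .
\]
The module $\Omega_{P/k}$ is free of rank $n$. Let $F=R^n$ and $G=R^c$, and let $\varphi\colon F\to G$ be the Jacobian matrix of $f_1,\dots,f_c$ with respect to a basis of $\Der_k(P)$. Its entries lie in $\fm$, and it is surjective on $U$. Hence
\[
T:=\Der_k(R)=\ker\varphi
\]
is locally free of rank $\rho$ on $U$. The Jacobian ideal $J$ is generated by the $c\times c$ minors of $\varphi$. By Cramer's rule,
\begin{equation}\label{eq:cramer}
J\cdot\coker\varphi=0 .
\end{equation}
The symbol $\Omega^i$ without subscript stands for $\Lambda^i\Omega_{R/K}$. On $U$, multiplication by $\diff t_1\wedge\dots\wedge\diff t_r$ identifies $\Omega^d$ with $\Lambda^\rho\Omega_{U/k}=(\det T)^{-1}$.

The next lemma rests on the well-known reflexivity of low exterior powers of differentials on a complete intersection, see~\cite{Ve}.

\begin{lemma}\label{lem:minors}
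For $\delta_1,\dots,\delta_{r+2}\in T$ and $y_1,\dots,y_{r+2}\in R$ we have $\det(\delta_a(y_i))\in J$.
\end{lemma}
\begin{proof}
Put $p=d-2$. The complex
\[
0\to\Sym^pG^*\to\Sym^{p-1}G^*\otimes F^*\to\dots\to\Lambda^pF^*
\]
has cokernel $\Lambda^p\Omega_{R/k}$ and is acyclic on $U$. By the acyclicity lemma \cite[Lemme~1.8]{PS}, a complex of finite free modules of length at most $\operatorname{depth}R$ which is acyclic on $U$ is acyclic. So $\Lambda^p\Omega_{R/k}$ has depth at least two, and each of its sections over $U$ comes from $\Lambda^pF^*$.

Let $\pi\in\Lambda^\rho F$ be the contraction of a generator of $\Lambda^nF$ with $\diff f_1\wedge\dots\wedge\diff f_c$. Its coordinates lie in $J$, and it generates $\det T$ on $U$. Contraction with $\pi$ is therefore an isomorphism $\Lambda^p\Omega_{U/k}\to\Lambda^{r+2}T|_U$. Thus $\delta_1\wedge\dots\wedge\delta_{r+2}$ is the contraction of $\pi$ with an element of $\Lambda^pF^*$, and it lies in $J\Lambda^{r+2}F$. Now pair it with lifts of the $\diff y_i$ to $F^*$.
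\end{proof}

\subsection{Traces with support}\label{sec:traces}

We work in the derived category of $R$, with derived tensor products. Complexes are cohomologically graded and obey the sign rule for super-vector spaces. In particular $\Sym$ means the supersymmetric power, which is a direct summand of the tensor power, and traces are supertraces.

We call a complex $C$ \emph{small} if it is perfect and exact on $U$. We then write $\chi(C)=\sum_i(-1)^i\ell(H^i(C))$. Let $C$ be small and let $Q$ be any complex. A morphism $u\colon C\to C\otimes Q$ is an element of
\[
H^0(C^\vee\otimes C\otimes Q)=H^0_\fm(C^\vee\otimes C\otimes Q).
\]
Its image under the evaluation map is the \emph{trace with support} $\tr_\fm(u)\in H^0_\fm(Q)$. Two properties follow from this definition exactly as for the usual trace. It is cyclic for morphisms between two small complexes. For $C$ small and $E$ perfect, the trace on $C\otimes E$ can be computed by first taking the partial trace over $E$. We need one further property.

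\begin{lemma}\label{lem:vanishing}
Let $C$ be small and let $Y,Z$ be perfect. Consider morphisms
\[
a\colon C\to Y,\qquad b\colon Y\to Z\otimes Q,\qquad e\colon Z\to C
\]
with $a\circ e=0$ and $b|_U=0$. Then $\tr_\fm((e\otimes1)\circ b\circ a)=0$.
\end{lemma}
\begin{proof}
The pair $(a,e)$ gives a class in $H^0$ of the small complex $Y\otimes C^\vee\otimes C\otimes Z^\vee$. Evaluation sends it to a class $z\in H^0_\fm(Y\otimes Z^\vee)$. The trace in question is $b_*z$, where $b_*\colon Y\otimes Z^\vee\to Q$ is adjoint to $b$. The image of $z$ in $H^0(Y\otimes Z^\vee)$ is $a\circ e=0$. Hence $z=\partial z'$ for some $z'\in H^{-1}(U,Y\otimes Z^\vee)$, with $\partial$ the connecting map of local cohomology. By naturality, $b_*z=\partial((b_*|_U)z')=0$.
\end{proof}

For a bounded complex $C$ of finite free modules, the Atiyah class $\at_C\colon C\to C\otimes\Omega^1[1]$ is obtained by applying $\diff$ to the matrices of the differential. We compose and tensor morphisms $C\to C\otimes\bigoplus_i\Omega^i[i]$ using the wedge product, for which $\bigoplus_i\Omega^i[i]$ is a commutative algebra. The class $\exp(\at_C)$ is natural in $C$ and multiplicative for tensor products, see \cite{Il,BuF}. For $C$ small, let
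\[
\ch_d(C)\in H^d_\fm(\Omega^d)
\]
be the component of degree $d$ of $\tr_\fm\exp(\at_C)$. The following form of the Riemann--Roch theorem is derived in Appendix~\ref{app:rr}.

\begin{proposition}\label{prop:rr}
There is a $K$-linear map $\int\colon H^d_\fm(\Omega^d)\to K$ such that $\int\ch_d(C)=\chi(C)$ for all small complexes $C$.
\end{proposition}

\section{Bessel symbols}\label{sec:bessel}

Let $\mT=(F\xrightarrow{\varphi}G)$ be the tangent complex, placed in degrees $0$ and $1$. Its symmetric powers are
\[
\Sym^q\mT=\bigl(\Sym^qF\to\Sym^{q-1}F\otimes G\to\Sym^{q-2}F\otimes\Lambda^2G\to\cdots\bigr).
\]
On $U$ this complex resolves $\Sym^qT$. Its higher cohomology therefore has finite length, and we can set
\[
h(q):=\sum_{i\geq1}(-1)^{i-1}\ell\bigl(H^i(\Sym^q\mT)\bigr).
\]
The algebra of \emph{tangential symbols} is
\[
S=\bigoplus_{q\geq0}S_q,\qquad S_q:=H^0(\Sym^q\mT)=\Gamma(U,\Sym^qT).
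\]
The last equality holds because $R$ has depth at least two. So $S$ is the ring of functions on the cotangent bundle $T^*U$ of $U$ over $k$.

Let $B\subset S$ be the subalgebra generated by $S_0=R$ and $S_1=T$. It is a domain of dimension at most $d+\rho=N+2$, by the dimension inequality. Its normalisation $\overline B$ is finite over $B$, since $B$ is essentially of finite type over $k$.

\begin{definition}
A Bessel symbol is an element of $S$ which is not integral over $B$.
\end{definition}

On the quadratic cone the symbols $b_j$ in \eqref{eq:bessel} are Bessel symbols. Indeed, they have weight $-1$ under dilations, whereas functions and vector fields have non-negative weights. The main theorem of this section says that this example is typical.

\begin{theorem}\label{thm:bessel}
Every ring $R$ as in Section~\ref{sec:setting} has a Bessel symbol.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:lower}, $h(q)$ grows at least like $q^{N+1}$. If there were no Bessel symbol, then by Proposition~\ref{prop:upper} it would agree for large $q$ with a polynomial of degree less than $N$.
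\end{proof}

The two propositions are proved in the next two sections. We first record the geometric meaning of the definition.

\begin{lemma}\label{lem:fibre}
A Bessel symbol exists if and only if $\overline B$ has a prime of height one containing $\fm$. If none exists, then there are $\delta_1,\dots,\delta_N\in T$ such that $S$ is a finite module over $R[\delta_1,\dots,\delta_N]$. These derivations generate $T$ on $U$.
\end{lemma}
\begin{proof}
The complement of $V(\fm)$ in the normal affine scheme $\Spec\overline B$ is $T^*U$. Its ring of functions $S$ equals $\overline B$ if and only if $V(\fm)$ has codimension at least two. This proves the first claim.

In that case $\dim B/\fm B=\dim\overline B/\fm\overline B\leq N$. The graded algebra $B/\fm B$ is generated in degree one over an infinite field. By Noether normalisation it is finite over the subalgebra generated by $N$ elements of degree one. Lift them to $\delta_1,\dots,\delta_N\in T$. By Nakayama's lemma in each degree, $B$ is finite over $R[\delta_1,\dots,\delta_N]$, and hence so is $S=\overline B$. On each fibre of $T^*U$ the $\delta_a$ are thus linear forms with finitely many common zeros, so they span the tangent space.
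\end{proof}

\section{The lower bound}\label{sec:lower}

In this section we deform $\varphi$ to a matrix which degenerates at a single smooth point.

\begin{proposition}\label{prop:lower}
For $q\geq1$ we have
\[
h(q)\geq\frac1d\sum_{b=0}^{q-1}\binom{b+d-1}{d-1}^2\binom{q-1-b+r}{r}.
\]
The right-hand side is a polynomial in $q$ of degree $2d+r-1=N+1$ with positive leading coefficient.
\end{proposition}

We start with the case to which we will deform.

\begin{lemma}\label{lem:model}
Let $O$ be a regular local ring containing $\mQ$, with regular parameters $z_1,\dots,z_d$. Let $\mT_0$ be the complex $(z_1,\dots,z_d,0,\dots,0)\colon O^{\rho+1}\to O$. Then $H^i(\Sym^q\mT_0)=0$ for $i\geq2$, and $\ell(H^1(\Sym^q\mT_0))$ is at least the sum in Proposition~\ref{prop:lower}.
\end{lemma}
\begin{proof}
We may assume that $O$ is a power series ring over a field. The complex $\Sym^q\mT_0$ has two terms, and its differential is
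\[
\sum_{i=1}^dz_i\frac{\partial}{\partial\xi_i}\colon O[\xi_1,\dots,\xi_{\rho+1}]_q\to O[\xi_1,\dots,\xi_{\rho+1}]_{q-1}.
\]
It is linear in the last $r+1$ variables, which accounts for the second binomial coefficient. So we consider only $\xi_1,\dots,\xi_d$. Put $D_a=\binom{a+d-1}{d-1}$ and $D_{-1}=0$. In degree $a$ with respect to $z$ and $b$ with respect to $\xi$, the cokernel has dimension at least $D_aD_b-D_{a-1}D_{b+1}$. The sum over $0\leq a\leq b$ is
\[
\binom{b+d}{d}D_b-\binom{b+d-1}{d}D_{b+1}=\frac{b+d}{d(b+1)}D_b^2\geq\frac1dD_b^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Write $R$ as the local ring of a closed point of an affine $K$-variety $X$ on which $\varphi$ is defined. Extending $K$ to its algebraic closure and choosing a point above the given one does not change lengths. So we assume that $K$ is algebraically closed, that $X\subset\mathbb A^m$ with coordinates $x_1,\dots,x_m$, and that the point is the origin.

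Choose a curve through the origin which is not contained in the singular locus. A branch of its normalisation gives an arc $\gamma\in X(K[[s]])$ with $\gamma(0)=0$ which is a smooth point of $X_{K((s))}$. Fix a $c\times n$ matrix $\psi_0$ over $K$ of rank $c-1$. For $c\times n$ matrices $\psi_1,\dots,\psi_m$ over $K$ set
\[
\varphi'=\varphi-\varphi(\gamma)+s\psi_0+s\sum_{i=1}^m(x_i-\gamma_i)\psi_i .
\]
Since $\varphi(0)=0$, this reduces to $\varphi$ modulo $s$. We claim that for general $\psi_1,\dots,\psi_m$ the following holds on $X_{K((s))}$.
\begin{itemize}
\item The matrix $\varphi'$ is surjective away from $\gamma$.
\item Over the local ring at $\gamma$ it is equivalent to the direct sum of an identity matrix and the matrix of Lemma~\ref{lem:model}.
\end{itemize}
At a geometric point $x\neq\gamma$, the affine map $(\psi_1,\dots,\psi_m)\mapsto\varphi'(x)$ is surjective. The matrices of rank less than $c$ have codimension $\rho+1>d$, so the first statement follows by counting dimensions. At $\gamma$ the value of $\varphi'$ is $s\psi_0$. Row and column operations split off an identity matrix of size $c-1$ and leave a row of $\rho+1$ functions vanishing at $\gamma$. Their differentials at $\gamma$ form the corresponding block of $\diff\varphi'$, and this block takes all values as the $\psi_i$ vary. So for a general choice these functions generate the maximal ideal, which gives the second statement. Matrices over $K$ are Zariski dense in those over $K((s))$, and the claim follows.

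Let $R'$ be the local ring of $X\times\Spec K[[s]]$ at the origin of the special fibre. Let $\fp$ be the ideal of $\gamma$, so that $R'/\fp=K[[s]]$ and $R'/sR'=R$. Let $\mT'$ be the complex over $R'$ defined by $\varphi'$, and put $H^i=H^i(\Sym^q\mT')$. For $i\geq1$ this module is supported on $V(\fp)$. Writing $H^i[s]$ for the kernel of $s$, we get
\[
\ell(H^i/sH^i)-\ell(H^i[s])=\ell(H^i_\fp),
\]
since both sides are additive and agree on $R'/\fp$ and on $K$. We also have exact sequences
\[
0\to H^i/sH^i\to H^i(\Sym^q\mT)\to H^{i+1}[s]\to0 .
\]
Taking the alternating sum over $i\geq1$, we obtain
\[
h(q)=\ell(H^1[s])+\sum_{i\geq1}(-1)^{i-1}\ell(H^i_\fp).
\]
As $\mT'_\fp$ is homotopy equivalent to $\mT_0$, the proposition follows from Lemma~\ref{lem:model}.
\end{proof}

\section{The upper bound}\label{sec:upper}

\begin{proposition}\label{prop:upper}
If $R$ has no Bessel symbol, then $h(q)$ agrees for large $q$ with a polynomial of degree less than $N$.
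\end{proposition}

We prove this in the following subsections. Throughout we assume that there is no Bessel symbol, and we fix $\delta_1,\dots,\delta_N$ as in Lemma~\ref{lem:fibre}.

\subsection{The complex $E$}\label{sec:E}

Let $W$ be free with basis $w_1,\dots,w_N$ and define $\theta\colon W\to F$ by $\theta(w_a)=\delta_a$. We set
\[
E:=\bigl(W\xrightarrow{\theta}F\xrightarrow{\varphi}G\bigr),\qquad\text{in degrees }-1,0,1 .
\]
It contains $\mT$ as a subcomplex, and its superdimension is $-N+n-c=2-d$. On $U$ the map $W\to T$ is surjective, with kernel a vector bundle $\cK$ of rank $d-2$. Hence
\[
E|_U\simeq\cK[1],\qquad\Sym^jE|_U\simeq(\Lambda^j\cK)[j].
\]
In particular $\Sym^jE$ is small for $j\geq d-1$. The basis of $W$ gives identifications $\det\cK\cong(\det T)^{-1}\cong\Omega^d$ on $U$.

The Atiyah class $\alpha:=\at_E$ has the two components $\diff\theta$ and $\diff\varphi$. So it factors through a chain map
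\[
\alpha_0\colon E\to\mT\otimes\Omega^1[1].
\]
For a local section $\kappa=\sum_a\kappa_aw_a$ of $\cK$ we have $(\diff\theta)\kappa=-\theta(\diff\kappa)$. Up to sign, $\alpha_0|_U$ is therefore the second fundamental form
\[
\II\colon\cK\to T\otimes\Omega^1,\qquad\II(\kappa)=\sum_a\delta_a\otimes\diff\kappa_a .
\]

\subsection{A Pfaffian}

For $\eta\in\Omega^2$ consider the map of vector bundles on $U$
\[
\det\cK\to\Sym^{d-2}T\otimes\Omega^d,\qquad
\kappa^{(1)}\wedge\dots\wedge\kappa^{(d-2)}\mapsto\II(\kappa^{(1)})\cdots\II(\kappa^{(d-2)})\wedge\eta .
\]
Using $\det\cK\cong\Omega^d$, we view it as an element $\beta_\eta\in S_{d-2}$.

\begin{lemma}\label{lem:pfaffian}
We have $\beta_\eta\in J\cdot S_{d-2}$.
\end{lemma}
\begin{proof}
By linearity we may take $\eta=\diff y_1\wedge\diff y_2$ with $y_1,y_2\in R$. Put $y_{2+i}=t_i$ for $1\leq i\leq r$. In this proof we use differential forms on $T^*U$ over $k$, and we regard the $\delta_a$ and $y_i$ as functions on $T^*U$. There are $N+r+2=2\rho$ of them. We claim that
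\begin{equation}\label{eq:jacobian}
\diff\delta_1\wedge\dots\wedge\diff\delta_N\wedge\diff y_1\wedge\dots\wedge\diff y_{r+2}=\pm\beta_\eta\,\vol ,
\end{equation}
where $\vol$ is the Liouville volume form.

Locally on $U$, choose a basis $\kappa^{(1)},\dots,\kappa^{(d-2)},v_1,\dots,v_\rho$ of $W$ of determinant one such that the $\kappa^{(i)}$ form a basis of $\cK$. Then the $\theta(v_i)$ form a basis of $T$. Let $\omega$ be the dual $\rho$-form on $U$. It corresponds to $\kappa^{(1)}\wedge\dots\wedge\kappa^{(d-2)}$, and
\[
\vol=\pm\,\omega\wedge\diff\theta(v_1)\wedge\dots\wedge\diff\theta(v_\rho),
\]
where $\diff\theta(v_i)$ is the differential of the function $\theta(v_i)$. For $w=\sum u_aw_a$ put $\lambda(w)=\sum u_a\,\diff\delta_a$. Then $\diff\delta_1\wedge\dots\wedge\diff\delta_N$ is the product of all the $\lambda(\kappa^{(i)})$ and $\lambda(v_i)$. For $\kappa\in\cK$, differentiating $\sum\kappa_a\delta_a=0$ gives $\lambda(\kappa)=-\sum\delta_a\,\diff\kappa_a$. By the definition of $\beta_\eta$, the product of the $\lambda(\kappa^{(i)})$ and the $\diff y_i$ is thus $\pm\beta_\eta\,\omega$. Finally $\lambda(v_i)$ differs from $\diff\theta(v_i)$ by a combination of forms pulled back from $U$, and these are killed by $\omega$. This proves \eqref{eq:jacobian}.

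On a symplectic manifold of dimension $2\rho$, any functions $g_1,\dots,g_{2\rho}$ satisfy
\[
\diff g_1\wedge\dots\wedge\diff g_{2\rho}=\pm\Pf(\{g_i,g_j\})\,\vol ,
\]
as one sees by pairing with the top exterior power of the Poisson bivector. In our case
\[
\{y_i,y_j\}=0,\qquad\{\delta_a,y_i\}=\delta_a(y_i),\qquad\{\delta_a,\delta_b\}=[\delta_a,\delta_b]\in S_1 .
\]
So each non-zero term of the Pfaffian matches every $y_i$ with some $\delta_a$. Grouping the terms by the set $I$ of these indices $a$, we find
\[
\beta_\eta=\sum_{|I|=r+2}\pm\det\bigl(\delta_a(y_i)\bigr)_{a\in I,\,i}\cdot\Pf\bigl([\delta_a,\delta_b]\bigr)_{a,b\notin I}.
\]
The determinants lie in $J$ by Lemma~\ref{lem:minors}. The Pfaffians have size $2(d-2)$ and lie in $S_{d-2}$.
\end{proof}

\subsection{Supertraces}

Let $\iota_j\colon\Sym^jE\to E^{\otimes j}$ and $p_j\colon E^{\otimes j}\to\Sym^jE$ be the inclusion and projection of this direct summand. For $j\geq d-1$ and morphisms $u_1,\dots,u_j\colon E\to E\otimes\bigoplus_i\Omega^i[i]$ we define
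\[
\Phi_j(u_1,\dots,u_j):=j!\,\tr_\fm\bigl(p_j\circ(u_1\otimes\dots\otimes u_j)\circ\iota_j\bigr)\in\bigoplus_iH^i_\fm(\Omega^i).
\]
This is symmetric and multilinear. It satisfies the classical recursion of Frobenius.

\begin{lemma}\label{lem:frobenius}
For $j\geq d-1$ we have
\[
\Phi_{j+1}(u_1,\dots,u_j,v)=\tr(v)\,\Phi_j(u_1,\dots,u_j)+\sum_{l=1}^j\Phi_j(u_1,\dots,u_lv,\dots,u_j).
\]
In particular,
\begin{align}
\Phi_{j+1}(u_1,\dots,u_j,1)&=(j+2-d)\,\Phi_j(u_1,\dots,u_j),\label{eq:identity}\\
\Phi_d(\alpha,\dots,\alpha)&=(d-1)\,\Phi_{d-1}(\alpha^2,\alpha,\dots,\alpha).\label{eq:top}
\end{align}
\end{lemma}
\begin{proof}
The complex $\Sym^{j+1}E$ is a direct summand of the small complex $\Sym^jE\otimes E$. The sum of all permutations of $j+1$ letters is $1+\sum_l(l,j+1)$ times the sum of all permutations of the first $j$ letters. By cyclicity, the left-hand side of the recursion is therefore $j!$ times the trace with support of
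\[
(p_j\otimes1)\circ(u_1\otimes\dots\otimes u_j\otimes v)\circ\Bigl(1+\sum_{l=1}^j(l,j+1)\Bigr)\circ(\iota_j\otimes1).
\]
Take the partial trace over the last factor $E$. The term $1$ produces the factor $\tr(v)$, and the transposition $(l,j+1)$ replaces $u_l$ by $u_lv$. The two special cases follow from $\tr(1)=2-d$ and $\tr(\alpha)\in H^1(\Spec R,\Omega^1)=0$.
\end{proof}

\begin{lemma}\label{lem:key}
We have $\Phi_{d-1}(\alpha^2,\alpha,\dots,\alpha)=0$.
\end{lemma}
\begin{proof}
The only component of $\alpha^2$ is a map $W\to G\otimes\Omega^2$. So $\alpha^2$ is a sum of chain maps
\[
u\colon E\xrightarrow{\ w^*\ }R[1]\xrightarrow{\ g\otimes\eta\ }\mT\otimes\Omega^2[2]\subset E\otimes\Omega^2[2],
\]
with $w^*\in W^*$, $g\in G$ and $\eta\in\Omega^2$. It suffices to show $\Phi_{d-1}(u,\alpha,\dots,\alpha)=0$. Up to a non-zero rational factor, this is the trace with support of
\[
\Sym^{d-1}E\xrightarrow{a}(\Sym^{d-2}E)[1]\xrightarrow{b}\Sym^{d-1}\mT\otimes\Omega^d[d]\xrightarrow{e\otimes1}\Sym^{d-1}E\otimes\Omega^d[d].
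\]
Here $a$ is contraction with $w^*$ and $e$ is the inclusion. The map $b$ applies $\alpha_0$ to all $d-2$ factors and then multiplies by $g\otimes\eta$.

We have $a\circ e=0$ because $w^*$ vanishes on $\mT$. By Section~\ref{sec:E}, the restriction $b|_U$ is a morphism
\[
(\det\cK)[d-1]\to\Sym^{d-1}T\otimes\Omega^d[d],
\]
that is, a class in $H^1(U,\Sym^{d-1}T)$. By construction this class is a rational multiple of $\beta_\eta\cdot[g]$, where $[g]$ is the image of $g$ under
\[
G\to\coker\varphi=H^1(\mT)\to H^1(U,T).
\]
Now $\beta_\eta\in JS_{d-2}$ by Lemma~\ref{lem:pfaffian}, and $J[g]=0$ by \eqref{eq:cramer}. Hence $b|_U=0$, and Lemma~\ref{lem:vanishing} applies.
\end{proof}

\begin{corollary}\label{cor:chi}
We have $\chi(\Sym^jE)=0$ for all sufficiently large $j$.
\end{corollary}
\begin{proof}
Write $\exp(\alpha)=1+\nu$ and let $j\geq d$. Since the exponential of the Atiyah class is natural and multiplicative, $\ch_d(\Sym^jE)$ is the component of degree $d$ of
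\[
\frac1{j!}\Phi_j(1+\nu,\dots,1+\nu)=\sum_{p=0}^j\frac{1}{p!\,(j-p)!}\,\Phi_j(\underbrace{\nu,\dots,\nu}_{p},1,\dots,1).
\]
Terms with $p>d$ have no such component. By \eqref{eq:identity}, the components for $p=d$ and $p=d-1$ are multiples of $\Phi_d(\alpha,\dots,\alpha)$ and $\Phi_{d-1}(\alpha^2,\alpha,\dots,\alpha)$. Both vanish, by \eqref{eq:top} and Lemma~\ref{lem:key}. For $p\leq d-2$, equation \eqref{eq:identity} gives
\[
\Phi_j(\nu,\dots,\nu,1,\dots,1)=(j-d+1)!\,\Phi_{d-1}(\nu,\dots,\nu,1,\dots,1).
\]
Proposition~\ref{prop:rr} now provides constants $c_p\in K$, independent of $j$, such that
\[
\chi(\Sym^jE)=\sum_{p=0}^{d-2}c_p\,\frac{(j-d+1)!}{(j-p)!}.
\]
After applying a $\mQ$-linear retraction $K\to\mQ$ we may assume $c_p\in\mQ$. The right-hand side then tends to zero as $j\to\infty$, and the left-hand side is an integer.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
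The complex $\Sym E=\Lambda W\otimes\Sym\mT$ is the Koszul complex of $\delta_1,\dots,\delta_N$ acting on $\Sym\mT$. Since $S$ is the module of cycles of degree zero in $\Sym\mT$, we have an exact sequence of Koszul complexes
\[
0\to\Lambda W\otimes S\to\Sym E\to\Lambda W\otimes(\Sym\mT/S)\to0,
\]
graded by the symmetric degree $j$. By Lemma~\ref{lem:fibre}, the homology of the first complex is finitely generated over $R$. So it vanishes for large $j$. The complex $\Sym^q\mT/S_q$ has cohomology of finite length, with Euler characteristic $-h(q)$. Corollary~\ref{cor:chi} thus gives
\[
\sum_{l=0}^N(-1)^l\binom Nl h(j-l)=-\chi(\Sym^jE)=0
\]
for large $j$. In other words, the $N$-th difference of $h$ is eventually zero.
\end{proof}

\section{From symbols to operators}\label{sec:operators}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
Let $A$ be a reduced finitely generated $k$-algebra which is a local complete intersection. The following are equivalent.
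\begin{enumerate}
\item $A$ is regular.
\item $\cD(A)=\Delta(A)$.
\item $\cD(A)$ is finitely generated as a left or as a right $\Delta(A)$-module.
\item There is a non-zero-divisor $a\in A$ with $a\,\cD(A)\,a\subset\Delta(A)$.
\end{enumerate}
\end{theorem}

Two difficulties separate this from Theorem~\ref{thm:bessel}. Leading terms can cancel in a sum of products of derivations, so the symbols of $\Delta(R)$ need not lie in $B$. Furthermore, a tangential symbol need not be the symbol of an operator. We deal with these in turn.

\subsection{Dimension at least two}

Let $R$ be as in Section~\ref{sec:setting}, with fraction field $Q$. We write $\sigma(L)\in S$ for the principal symbol of $L\in\cD(R)$.

\begin{lemma}\label{lem:valuation}
Let $V$ be a valuation ring of the fraction field of $B$ which contains $B$, and let $I$ be an ideal of $R$. Then $\sigma(L)\in IV$ for every non-zero $L\in I\Delta(R)$. In particular, the principal symbols of $\Delta(R)$ lie in $\overline B$.
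\end{lemma}
\begin{proof}
The ring $V_0=V\cap Q$ is a valuation ring containing $R$. So $V_0T\subset\Der_k(Q)$ is free, with a basis $\epsilon_1,\dots,\epsilon_\rho$ taken from $T$. Write each $\delta\in T$ as $\sum_lc_l(\delta)\epsilon_l$, and let $O\subset V_0$ be the $R$-algebra generated by all the $c_l(\delta)$. Comparing coefficients in $[\epsilon_i,\delta]$ gives
\[
\epsilon_i(c_l(\delta))=c_l([\epsilon_i,\delta])-\sum_mc_m(\delta)\,c_l([\epsilon_i,\epsilon_m]).
\]
Hence $\epsilon_i(O)\subset O$. As also $[\epsilon_i,\epsilon_m]\in\sum_lO\epsilon_l$, the left $O$-span of the ordered monomials $\epsilon^\mu=\epsilon_1^{\mu_1}\cdots\epsilon_\rho^{\mu_\rho}$ is a ring. It contains $\Delta(R)$. Thus $L=\sum a_\mu\epsilon^\mu$ with $a_\mu\in IO$. The symbols of the $\epsilon_i$ are algebraically independent over $Q$, so $\sigma(L)$ is the part of highest degree of this expression. It lies in $IV$. For the last claim take $I=R$, and recall that $\overline B$ is the intersection of all such $V$.
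\end{proof}

\begin{proposition}\label{prop:normal}
There is no non-zero $a\in R$ with $a\,\cD(R)\,a\subset\Delta(R)$.
\end{proposition}
\begin{proof}
Suppose there is one. Put $\cD=\cD(R)$ and let $\cG=\gr\cD$ be the graded ring for the order filtration. Then $B\subset\cG\subset S$, and $a^2\cG\subset\overline B$ by Lemma~\ref{lem:valuation}. So $\cG$ is a finite $B$-module. In particular it is a Noetherian domain contained in $\overline B$.

By Theorem~\ref{thm:bessel} and Lemma~\ref{lem:fibre}, the ring $\overline B$ has a prime $\fP$ of height one containing $\fm$. Let $v$ be the discrete valuation of $\overline B_\fP$, and put $\fq=\fP\cap\cG$. Since $\cG$ is universally catenary and $\overline B$ is finite over it, $\fq$ has height one by the dimension formula.

Choose a regular sequence $x,y\in\fm$. Passing to powers, we may assume $v(x),v(y)>2v(a)$. Let $I=(x,y)$. For non-zero $L\in I\cD$ we have $aLa\in I\Delta(R)$, so Lemma~\ref{lem:valuation} gives $v(\sigma(L))>0$. Thus $\gr(I\cD)\subset\fq$. In terms of the multiplicity $e_\fq$ of Appendix~\ref{app:mult}, this means
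\begin{equation}\label{eq:positive}
e_\fq(\cD/I\cD)>0 .
\end{equation}

On the other hand, consider the right $\cD$-module $M=\cD/x\cD$. We have $\gr M=\cG/x\cG$, so $e_\fq(M)$ is finite. Left multiplication by $y$ is an endomorphism of $M$ with cokernel $\cD/I\cD$. It is injective: if $yL\in x\cD$, then $L(R)\subset xR$ because $x,y$ is a regular sequence, and so $x^{-1}L\in\cD$. Additivity now gives $e_\fq(\cD/I\cD)=0$, contradicting \eqref{eq:positive}.
\end{proof}

\subsection{Dimension one}

\begin{lemma}\label{lem:curve}
Let $R$ be a reduced, non-regular local ring of dimension one, essentially of finite type over $k$. There is no non-zero-divisor $a$ with $a\,\cD(R)\,a\subset\Delta(R)$.
\end{lemma}
\begin{proof}
Let $\overline R$ be the normalisation and $\fc$ the conductor. Then $\fc$ is a proper ideal of $R$ containing a non-zero-divisor. Derivations of $R$ preserve the minimal primes, and they extend to $\overline R$ by Seidenberg's theorem~\cite{Se}. So $\Delta(R)$ preserves $\fc$ and all its powers.

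Let $z$ generate the Jacobson radical of the regular semilocal ring $\overline R$. Then $\diff z$ is unimodular in the projective module $\Omega_{\overline R/k}$, so there is a derivation $\partial$ of $\overline R$ with $\partial z=1$. For $b\in\fc$, the operators $b\partial^i$ map $\overline R$ into $R$ and hence belong to $\cD(R)$.

Suppose that $a$ exists. Given $j$, we can write $z^i=au$ with $u\in\fc^j$ if $i$ is large. The operator $ab\partial^ia\in\Delta(R)$ sends $u$ to $i!\,ab$. Therefore $a\fc\subset\bigcap_j\fc^j=0$, a contradiction.
\end{proof}

\subsection{The global statement}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (1)$\Rightarrow$(2) is Grothendieck's theorem \cite[16.11.2]{EGA}, and (2)$\Rightarrow$(3) is trivial.

The total ring of fractions of $A$ is regular. So for each $L\in\cD(A)$ there is a non-zero-divisor $a$ with $aL\in\Delta(A)$ and $La\in\Delta(A)$. Under (3), choose one such $a$ for all members of a finite set of generators. Then $a\cD(A)$ or $\cD(A)a$ is contained in $\Delta(A)$, which gives (4).

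Now assume (4), and suppose that $A$ is not regular. Let $\fp$ be a generic point of the singular locus and $R=A_\fp$. Since $\cD(R)=R\,\cD(A)$, we have $a\,\cD(R)\,a\subset\Delta(R)$. As $A$ is reduced, $\dim R\geq1$, and Lemma~\ref{lem:curve} excludes $\dim R=1$. Write $R$ as the quotient of a regular local ring, essentially of finite type over $k$, by a regular sequence. By successively dividing out those members which are not in the square of the maximal ideal, we arrive at the setting of Section~\ref{sec:setting}. This contradicts Proposition~\ref{prop:normal}.
\end{proof}

For Nakai's conjecture itself, reducedness need not be assumed.

\begin{corollary}\label{cor:nakai}
Let $A$ be a finitely generated $k$-algebra which is a local complete intersection. If $\cD(A)$ is generated by $A$ and $\Der_k(A)$, then $A$ is regular.
\end{corollary}
\begin{proof}
Let $R$ be the localisation of $A$ at a minimal prime, and choose a coefficient field of $R$ containing $k$. Every endomorphism of $R$ which is linear over this field is a differential operator. In characteristic zero all derivations preserve the nilradical, so by hypothesis all these endomorphisms preserve the maximal ideal of $R$. Hence that ideal is zero. So $A$ is generically reduced and Cohen--Macaulay, and therefore reduced. Now apply Theorem~\ref{thm:main}.
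\end{proof}

\section{Open questions}\label{sec:open}

\subsection{Operators of order two}
The Bessel operators have order two, as do the operators found in \cite{LXZ,YZZ}. Singh~\cite{Si} conjectured that every singular hypersurface has an operator of order two which is not a combination of products of at most two derivations. One can ask the same for complete intersections. Our argument is asymptotic in the order and does not answer this.

\subsection{Quantisation of Bessel symbols}
The proof of Proposition~\ref{prop:normal} is indirect. We do not know whether some Bessel symbol is always the principal symbol of a differential operator.

\subsection{Other singularities}
The passage from symbols to operators uses only normality. So Nakai's conjecture would follow for any class of normal singularities for which Theorem~\ref{thm:bessel} can be established. Rational singularities are a natural candidate.

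\appendix
\section{Riemann--Roch and multiplicities}

\subsection{Proof of Proposition~\ref{prop:rr}}\label{app:rr}

Write $R=\cO_{X,x}$ for a closed point $x$ of an integral projective $K$-variety $X$, and let $\pi\colon Y\to X$ be a projective resolution of singularities. A small complex $C$ extends by zero to a perfect complex on $X$, again denoted by $C$. We use two standard results.

The first is the Riemann--Roch theorem of Baum, Fulton and MacPherson \cite[Theorem~18.3 and Example~18.3.12]{Fu}. It states that
\[
\chi(X,C)=\deg\bigl(\ch^X_x(C)\cap\tau_X(\cO_X)\bigr),
\]
where $\ch^X_x$ is the localised Chern character and $\tau_X(\cO_X)$ is the Todd class. The right-hand side can be computed on any neighbourhood of $x$. On a small neighbourhood $X$ is a complete intersection with trivial virtual tangent bundle, so there $\tau_X(\cO_X)=[X]$ by \cite[Corollary~18.3.1]{Fu}. With the projection formula we get
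\[
[R/\fm:K]\,\chi(C)=\deg\bigl(\ch_d(C)\cap[X]\bigr)=\deg\bigl(\ch_d(\pi^*C)\cap[Y]\bigr),
\]
with Chern characters taken in Chow theory.

The second result is that, on a smooth projective variety in characteristic zero, the Chern character of a perfect complex in Hodge cohomology is the trace of the exponential of its Atiyah class, up to a universal sign in each degree. Atiyah classes and traces commute with pullback. See \cite[Chapter~V]{Il} and \cite{BuF}. It follows that the composite
\[
H^d_\fm(\Omega^d)\to H^d(X,\Omega^d_{X/K})\to H^d(Y,\Omega^d_{Y/K})\to K
\]
sends the class $\ch_d(C)$ of Section~\ref{sec:traces} to $\pm[R/\fm:K]\,\chi(C)$, with a sign independent of $C$. We take for $\int$ the appropriate multiple of this composite. \qed

\subsection{Multiplicities of filtered modules}\label{app:mult}

Let $\cD$ be a positively filtered ring such that $\cG=\gr\cD$ is commutative and Noetherian, and let $\fq$ be a prime of $\cG$. A finitely generated right $\cD$-module $M$ has a good filtration, and we set
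\[
e_\fq(M):=\ell_{\cG_\fq}\bigl((\gr M)_\fq\bigr)\in\{0,1,2,\dots,\infty\}.
\]
This does not depend on the good filtration. Indeed, any two good filtrations are joined, up to a shift, by a finite chain in which neighbours satisfy $M_i\subset M'_i\subset M_{i+1}$. For such a pair, both graded modules are extensions built from $\bigoplus M'_i/M_i$ and $\bigoplus M_{i+1}/M'_i$. A good filtration induces good filtrations on submodules and quotients, with an exact sequence of graded modules. So $e_\fq$ is additive in short exact sequences. For these properties of good filtrations see \cite[Appendix~D]{HTT}.

\end{document}
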